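\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{theointro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{art}[theorem]{}

\begin{document}

\title[Coleman integration in almost linear time]{Coleman integration over finite extensions of $\Q_p$\\ in time almost linear in the degree and the precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

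\begin{abstract}
Let $K/\Q_p$ have degree $n$, and let $X/K$ be a curve of fixed genus with good reduction. We compute Coleman integrals of the second kind on $X$ modulo $p^N$ in $(n(N+\mu))^{1+\varepsilon}(\log p)^{O(1)}$ expected bit operations. Here $p^\mu$ is the $p$-part of the number of points on the reduced Jacobian. The prime, the ramification, the residue degree and the Newton polygon are arbitrary. As an application, we compute the zeta function of any curve of fixed genus over $\F_{p^n}$ in expected time $n^{2+\varepsilon}(\log p)^{O(1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background}

Coleman \cite{Co} defined $p$-adic integrals of differentials of the second kind on varieties with good reduction. Chabauty's method needs their numerical values, and several algorithms provide them.

For a hyperelliptic curve of fixed genus over $\Q_p$, the algorithm of Balakrishnan, Bradshaw and Kedlaya \cite{BBK} rests on a Frobenius computation of cost $\widetilde O(pN^2)$ at precision $N$. Best obtained the bound $\widetilde O(p^{1/2}N^{5/2}+N^4\log p)$ in \cite{Be1}, and treated superelliptic curves over unramified fields in \cite{Be2}. Balakrishnan and Tuitman \cite{BT} handled general curves over $\Q_p$. Recently Cai and Keller \cite[Theorem~1]{CK} gave an algorithm over every finite extension $K/\Q_p$, for a curve presented by a triple $(Q,W^0,W^\infty)$ with good reduction. They prove precision bounds, but no bound on the running time.

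\subsection*{Motivation}

If $[K:\Q_p]=n$, an integer of $K$ modulo $p^N$ occupies about $nN\log p$ bits. We ask whether Coleman integrals can be computed in roughly that much time. Each of the usual methods loses a factor.

\begin{itemize}
\item \emph{Lifting Frobenius.} The series used in \cite{BBK,BT,CK} have on the order of $pN$ terms or more, so they take about $pnN^2$ digits to store. In \cite{CK}, the size of the residue field replaces $p$ when $K$ has no nontrivial automorphism.
\item \emph{Using the group law.} One can multiply a divisor class by the order of the reduced Jacobian and then integrate near the origin. Even if that order is known, the multiplication takes a number of group operations proportional to the residue degree. For unramified $K$ its cost is quadratic in $n$.
\item \emph{Binary splitting.} Caruso, Mezzarobba, Takayama and Vaccon \cite{CMTV} solve differential equations inside a disc of convergence in time $\widetilde O(N)$, with $K$ fixed. Each multiplication in their exact model of $K$ can add to the height a constant depending on $K$. For a general defining polynomial, this constant grows linearly with $n$.
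\end{itemize}

\subsection*{Main result}

The genus $g\geq1$ is fixed, and so is the format in which curves are written down. Precisely, we fix a scheme $T$ of finite type over $\Z$ and a smooth projective family $\mathcal X\to T$ of geometrically connected curves of genus $g$. An input curve $X$ is the generic fiber over a point of $T(\OO_K)$. There are two main examples.

\begin{itemize}
\item Let $T$ be the Hilbert scheme of smooth curves of genus $g$ and degree $2g+1$ in $\P^{g+1}$. Then every curve of genus $g$ with good reduction and a rational point occurs, over every $K$.
\item A triple with good reduction in the sense of \cite{CK} defines a smooth model, glued from a finite free $\OO_K[x]$-algebra and a finite free $\OO_K[1/x]$-algebra \cite[Proposition~3.8]{CK}. For triples of bounded degree, let $T$ parametrize the multiplication tables and gluing matrices of such models.
\end{itemize}

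Cover $\mathcal X\times_T\mathcal X$ by finitely many sets $\mathcal V\times_{T'}\mathcal V$, where $T'\subset T$ and $\mathcal V\subset\mathcal X_{T'}$ are affine open and $H^1_\dR(\mathcal X_{T'}/T')$ is free. For each of them, fix forms $\omega_1,\dots,\omega_{2g}\in\Omega^1(\mathcal V/T')$ representing the restriction of a basis. A pair $P,R\in X(K)$ is an $\OO_K$-point of one of these sets. The corresponding $\omega_i$ are of the second kind on $X$, are regular at $P$ and $R$, and give a basis of $H^1_\dR(X)$.

\begin{theointro}[Coleman integration in almost linear time]\label{thm:main}
Fix $\mathcal X\to T$ and $\varepsilon>0$. There is a Las Vegas algorithm with the following property. Its input is a prime $p$, an extension $K/\Q_p$ of degree $n$, a curve $X/K$ given by a point of $T(\OO_K)$, points $P,R\in X(K)$, and an integer $N\geq1$. It returns $I_1,\dots,I_{2g}\in K$ with
\[
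I_i-\int_P^R\omega_i\in p^N\OO_K ,
\]
in an expected number of bit operations
\[
O\bigl((n(N+\mu))^{1+\varepsilon}(\log p)^{C}\bigr).
\]
Here $C$ depends only on $g$, and $\mu$ is the $p$-adic valuation of the number of points on the Jacobian of the reduction of $X$. The integer $\mu$ need not be known in advance.
\end{theointro}

Any other differential of the second kind regular at $P$ and $R$ has the form $\sum a_i\omega_i+dh$. Its integral is $\sum a_i\int_P^R\omega_i+h(R)-h(P)$, and finding the $a_i$ and $h$ is a Riemann--Roch computation independent of $N$. So Theorem~\ref{thm:main} covers the integrals of \cite[Theorem~1]{CK}, after raising $N$ by the valuation of a denominator of the $a_i$.

The integer $\mu$ is the valuation of the determinant of the Frobenius linear system, and it also enters the precision loss in \cite{BBK,CK}. By the Weil bound, $\mu\leq g(f+2)$, where $f$ is the residue degree. When $\mu=O(N)$, for instance when $N\geq f$, the running time matches the size of the output up to a factor $(nN)^\varepsilon(\log p)^{O(1)}$.

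\begin{theointro}[Zeta functions]\label{thm:zeta}
Fix $\mathcal X\to T$ and $\varepsilon>0$. Given a point of $T(\F_{p^n})$, the matrix of the $p$-power Frobenius on the first crystalline cohomology of its fiber can be computed modulo $p^N$ in expected time $O((nN)^{1+\varepsilon}(\log p)^C)$. The zeta function of the fiber can be computed in expected time $O(n^{2+\varepsilon}(\log p)^C)$.
\end{theointro}

Taking for $T$ the Hilbert scheme of tricanonical curves, or of plane cubics if $g=1$, covers all curves of genus $g$. For comparison, the algorithms of Kedlaya and Tuitman \cite{Ke,Tu} are cubic in $n$ and linear in $p$. Pila's algorithm \cite{Pi} is polynomial in $n\log p$, with an exponent growing with $g$. Hubrechts \cite{Hu2} reached $n^{2.667}$ in certain hyperelliptic families for fixed $p$. Quasi-quadratic bounds were known in ordinary cases through canonical lifts; see Lercier--Lubicz \cite{LL} and, with polynomial dependence on $\log p$, Robert \cite{Ro}.

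\subsection*{The algorithm}

The proof has three ingredients.

\begin{enumerate}
\item We replace $\OO_K$ by a ring $\Z[x]/(x^{4n}+r)$ with $\deg r<2n$, which maps densely to $\OO_K$. In this ring a multiplication adds only $O(\log pn)$ to the height. The bit-burst method of \cite{CC,CMTV} then computes parallel transport in time almost linear in $nN$.
\item We place the $p$-power Frobenius of the Jacobian inside an isogeny whose degree has only small prime factors, all different from $p$, and we lift that isogeny. This idea is Robert's \cite{Ro} and builds on Kani's lemma \cite{Kan}. Robert uses it for canonical lifts. We combine it with parallel transport for pointed abelian schemes, which requires no ordinarity and relates the Coleman integrals of the Jacobian to those of its Frobenius twist.
\item We perform this step over $\OO_K/p$. As in the argument of Dwork used in \cite{BO2}, $O(\log n)$ twists bring us to the unramified subfield. There we solve a semilinear equation by repeated doubling, using the modular composition of Kedlaya and Umans \cite{KU}.
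\end{enumerate}

Randomness is used only to write one integer, depending on $p$ alone, as a sum of four squares. For fixed $p$ the algorithm is therefore deterministic.

The result is a complexity bound. The constants depending on $g$ are very large, and the algorithm has not been implemented. We do not obtain polynomial dependence on $g$, we do not remove the term $\mu$, and we do not treat bad reduction.

\subsection*{Organization of the paper}

Section~\ref{sec:arith} constructs the exact model of $K$, and Section~\ref{sec:transport} uses it for parallel transport. Section~\ref{sec:moduli} interprets Coleman integrals as a horizontal functional on a moduli space. Sections~\ref{sec:isog} and~\ref{sec:frob} compute isogenies and the action of Frobenius. Section~\ref{sec:integrals} gives the integration algorithm and its precision bound, and proves both theorems.

\subsection*{Notation}

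The field $K$ has degree $n=ef$, ring of integers $\OO$, and residue field $k$ with $p^f$ elements. We normalize $v(p)=1$, and the valuation of a matrix is the least valuation of an entry. Put $\OO_N=\OO/p^N$. Let $W\subset\OO$ be the Witt ring of $k$, with Frobenius $\sigma$.

The field is given by a monic $m\in\Z_p[x]$ with $\OO=\Z_p[x]/(m)=\Z_p[\xi]$. Such an $m$ always exists \cite[III, \S6]{Se}. Elements are written in the basis $1,\xi,\dots,\xi^{n-1}$, and the input is read to the precision that the algorithm requests.

A computation at precision $N$ is \emph{fast} if, for every $\varepsilon>0$, it can be done in $O((nN)^{1+\varepsilon}(\log p)^C)$ bit operations on a random access machine, with $C$ depending only on $g$. A sequence of $(\log pnN)^{O(1)}$ fast computations at precision $O(N+\log n)$ is again fast.

\section{Arithmetic in $K$}\label{sec:arith}

\begin{lemma}\label{lem:basic}
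The following computations are fast.
\begin{enumerate}
\item Ring operations in $\OO_N$, testing for units, and inverting units.
\item Finding $v(a)$ and dividing by $a$, for $a\in\OO$ with $v(a)=O(N)$.
\item Evaluating a polynomial of degree $O(n)$ over $\Z/p^N$ at an element of $\OO_N$.
\item Applying the inclusion $W/p^N\to\OO_N$, and applying $\sigma^j$ to $W/p^N$ for $0\le j\leq f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use fast polynomial arithmetic, a gcd modulo $p$, and Newton iteration.

(2) Squarefree decomposition gives a monic $m_0\in\Z[x]$, irreducible modulo $p$, with $m\equiv m_0^e\pmod p$. A uniformizer is $\pi=m_0(\xi)$ if $e>1$, and $\pi=p$ otherwise. The least valuation of a coordinate of $a$ is $\lfloor v(a)\rfloor$. Hence a binary search finds the $j<e$ for which $\pi^ja$ is a unit times a power of $p$.

(3) This is modular composition over $\Z/p^N$. It costs $O((nN\log p)^{1+\varepsilon})$ by \cite[Theorem~7.1]{KU}; see also \cite{Hu1}.

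(4) Write $W=\Z_p[z]/(m_0)$. Newton iteration gives the root of $m_0$ in $\OO$ congruent to $\xi$ modulo $\pi$, and the root $\sigma(z)\in W$ congruent to $z^p$. We get $\sigma^j(z)$ by $O(\log f)$ compositions. Now apply (3).
\end{proof}

Binary splitting needs an exact ring in which heights grow slowly. That ring need not be a domain, and it need not embed in $K$. We use this freedom to choose its defining polynomial.

\begin{proposition}\label{prop:model}
There are a ring $\mathfrak O=\Z[x]/(\widetilde m)$ of rank $4n$, whose construction is fast, a homomorphism $\ev\colon\mathfrak O\to\OO$, and a function $\hgt\colon\mathfrak O\to\mathbb R_{\geq0}$ with the following properties.
\begin{enumerate}
\item We have $\hgt(ab)\leq\hgt a+\hgt b$ and $\hgt(a\pm b)\leq1+\max(\hgt a,\hgt b)$. An integer $c$ has height $O(\log pn+\log(1+|c|))$. Ring operations on elements of height at most $H$ cost $\widetilde O(nH)$.
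\item If $\hgt a\leq N(\log pnN)^{O(1)}$, then computing $\ev(a)$ modulo $p^N$ is fast.
\item Given an element of $\OO_N$, it is fast to find a preimage in $\mathfrak O$ of height $O(N\log p+\log n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $d=1+\lfloor\log_pn\rfloor$ and $\kappa=2d+1$, so that $p^\kappa\leq p^3n^2$. The element $m'(\xi)$ generates the different, so $v(m'(\xi))<1+v(e)\leq d$ by \cite[III, \S6]{Se}. Let $r\in\Z[x]$ have degree less than $2n$ and coefficients in $[0,p^\kappa)$, with
\[
r\equiv m-x^{4n}\pmod{(m^2,p^\kappa)}.
\]
Put $\widetilde m=x^{4n}+r$. Then $\widetilde m(\xi)\equiv0$ and $\widetilde m'(\xi)\equiv m'(\xi)$ modulo $p^\kappa$. By Hensel's lemma, $\widetilde m$ has a root $\xi'\in\OO$ with $\xi'\equiv\xi\pmod p$, and Newton iteration computes it fast. Define $\ev(x)=\xi'$.

(1) Let $\|a\|$ be the sum of the absolute values of the coefficients of the representative of $a$ of degree less than $4n$. Put $\gamma=2np^\kappa$, so that $\|r\|\leq\gamma$. A product of two representatives has degree less than $8n$. Replacing $x^{4n}$ by $-r$ once brings the degree below $6n$, and doing so again brings it below $4n$. Thus a product in $\mathfrak O$ takes three polynomial multiplications, and
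\[
\|ab\|\leq\gamma^2\|a\|\,\|b\|.
\]
The function $\hgt a=\log_2(\gamma^2\max(1,\|a\|))$ has the stated properties.

(2) Reduce the coefficients modulo $p^N$ and apply Lemma~\ref{lem:basic}(3).

(3) The $\Z_p$-linear endomorphism of $\OO$ sending $\xi^i$ to $\xi'^i$ for $i<n$ is the identity modulo $p$. So there is a unique preimage of degree less than $n$ with coefficients in $[0,p^N)$. To find it, solve the problem modulo $p^{\lceil N/2\rceil}$, compute the residual by (2), divide it by $p^{\lceil N/2\rceil}$, and solve modulo $p^{\lfloor N/2\rfloor}$. This recursion has $O(\log N)$ levels, and the total work on each level is fast.
\end{proof}

\section{Computing parallel transport}\label{sec:transport}

\begin{art}[Fixed data]\label{art:fixed}
A scheme of finite type over $\Z$ is \emph{fixed} if it does not depend on the input. The same word applies to morphisms, vector bundles, bundle maps and connections. For such objects we choose finite affine covers, bases and formulas once and for all.

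An \emph{operation} in a local ring is a ring operation, a unit test, or the inversion of a unit. A point with values in a local ring lies in a single chart, so a fixed map is evaluated on it in $O(1)$ operations.

On a smooth fixed scheme we take connected charts with \'etale coordinates $t=(t_1,\dots,t_r)$. An $\OO_1$-point has a unique lift with prescribed lifts of its coordinates, and Newton iteration computes this lift fast.
\end{art}

In this section $S$ is a fixed smooth scheme over $\Z$, and $(D,\nabla)$ is a fixed bundle of rank $\rho$ with integrable connection. We assume that its $p$-curvature is nilpotent for every $p$.

Let $u,u'\in S(\OO)$ be congruent modulo $p^\kappa$, where $\kappa\geq1$. The segment $t(u)+z(t(u')-t(u))$ lifts to a unique point of $S(\OO\langle z\rangle)$ congruent to $u$ modulo $p$. We call it the \emph{path} from $u$ to $u'$. Let $Y(z)=\sum Y_iz^i$ be the fundamental matrix of horizontal sections along this path, with $Y_0=1$.

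\begin{lemma}\label{lem:conv}
We have $v(Y_i)\geq\kappa$ for $i\geq1$. There is a constant $c$, depending only on the fixed data, such that $v(Y_i)\geq N$ whenever $N\geq\kappa$ and $i\geq cN/\kappa$.
\end{lemma}

\begin{proof}
By Taylor's formula,
\[
Y_i=\sum_{|\beta|=i}G_\beta(u)\,\frac{(t(u')-t(u))^\beta}{\beta!},
\]
where $G_\beta$ is the integral matrix of $\nabla_1^{\beta_1}\cdots\nabla_r^{\beta_r}$ on the dual bundle. Hence $v(Y_i)\geq i\kappa-(i-1)/(p-1)\geq\kappa$. The middle term is at least $i\kappa/2$ unless $p=2$ and $\kappa=1$.

In that case, $\nabla_a^2$ reduces modulo $2$ to a nilpotent linear operator. So $\nabla_a^{2\rho}$ is divisible by $2$, and $v(Y_i)\geq i/(2\rho)-r$.
\end{proof}

We call $\tau_{u,u'}=Y(1)\colon D_u\to D_{u'}$ the \emph{parallel transport}. It is the usual Taylor isomorphism. In particular it is independent of the chart, and $\tau_{u',u''}\tau_{u,u'}=\tau_{u,u''}$; see \cite[\S4]{BO1}.

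\begin{proposition}\label{prop:transport}
Given $u,u'\in S(\OO)$ congruent modulo $p$, computing $\tau_{u,u'}$ modulo $p^N$ is fast. Only $u$ and $u'$ modulo $p^N$ are needed.
\end{proposition}

\begin{proof}
\emph{A polynomial system.} Fix a regular function $w$ on the chart that generates its function field over $\Q(t)$, and let $d$ be the degree of this extension. If $Y$ is horizontal, the block column $U=(Y,wY,\dots,w^{d-1}Y)$ satisfies a fixed system
\begin{equation}\label{eq:system}
\Delta(t)\,\frac{\partial U}{\partial t_a}=B_a(t)\,U\qquad(1\leq a\leq r),
\end{equation}
with $0\neq\Delta\in\Z[t]$ and matrices $B_a$ over $\Z[t]$. The identities behind \eqref{eq:system} hold on the whole chart, because the chart is integral. The polynomial $\Delta$ may vanish at $u$, so we choose the intermediate points with some care.

\emph{Intermediate points.} Put $J=\lceil\log_2N\rceil$ and $\kappa_j=\min(2^j,N)$ for $0\leq j\leq J$. We find $a_j\in\mathfrak O^r$ with
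\begin{equation}\label{eq:points}
\begin{gathered}
\ev(a_j)\equiv t(u)\pmod{p^{\kappa_j}},\qquad \hgt a_j=O(\kappa_j\log p+\log n),\\
v(\Delta(\ev a_j))=O(\kappa_j).
\end{gathered}
\end{equation}
Proposition~\ref{prop:model}(3) gives a vector $a$ with the first two properties. Let $b\,t^\beta$ be a monomial of $\Delta$ of maximal total degree. The finite difference of $\Delta$ of order $\beta$ and step $p^{\kappa_j}$ is the constant $\beta!\,b\,p^{\kappa_j|\beta|}$. This constant is an integer combination of the values of $\Delta$ at the boundedly many points $a+p^{\kappa_j}\beta'$ with $0\leq\beta'\leq\beta$. One of these points therefore has all three properties, and we find it by trying them all.

Let $u_j\in S(\OO)$ be the point congruent to $u$ with coordinates $\ev(a_j)$. Then $u_j\equiv u\pmod{p^{\kappa_j}}$, and $u_j$ can be computed to any precision.

\emph{One step.} Restrict \eqref{eq:system} to $t=a_j+z(a_{j+1}-a_j)$. The Taylor coefficients of $U$ satisfy the image under $\ev$ of a recurrence of bounded order
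\[
(i+1)\Delta(a_j)\,U_{i+1}=\sum_{l\geq0}C_l(i)\,U_{i-l}.
\]
The entries of the $C_l$ are polynomials of degree at most one in $i$, with coefficients in $\mathfrak O$ of height $O(\kappa_j\log p+\log n)$. The initial value $U_0$ is determined by $w(u_j)$.

By Lemma~\ref{lem:conv}, the first block of $U_0+\dots+U_L$ is $\tau_{u_j,u_{j+1}}$ modulo $p^N$, for some $L=O(N/\kappa_j)$. This number of terms does not depend on the zeros of $\Delta$. Append the partial sum to the state vector of the recurrence. The final state is then the initial state multiplied by a product of $L$ matrices of bounded size over $\mathfrak O$, and divided by $L!\,\Delta(a_j)^L$.

We compute the product exactly with a balanced product tree. By Proposition~\ref{prop:model}(1), the heights on each level add up to
\[
O\bigl(L(\kappa_j\log p+\log nN)\bigr)=O(N\log pnN),
\]
so the tree costs $\widetilde O(nN\log p)$. By \eqref{eq:points}, the image of the denominator has valuation $O(L\kappa_j)=O(N)$. Applying $\ev$ at precision $O(N)$ and dividing gives $\tau_{u_j,u_{j+1}}$ modulo $p^N$.

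\emph{Conclusion.} Lemma~\ref{lem:conv} gives $\tau_{u_J,u}\equiv1\pmod{p^N}$, so the product of the $J$ steps is $\tau_{u_0,u}$ modulo $p^N$. Treat $u'$ in the same way with the same $a_0$, and return $\tau_{u_0,u'}\tau_{u_0,u}^{-1}$.
\end{proof}

\section{Pointed abelian schemes}\label{sec:moduli}

\begin{art}[Moduli]\label{art:moduli}
Let $(A,\lambda)$ be a principally polarized abelian scheme of dimension $G$. Let $L_A$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric and induces the polarization $2\lambda$. An \emph{embedded abelian scheme} is such an $A$ together with an embedding in $\P^h$, where $h=6^G-1$, by the complete linear system of $L_A^3$. This embedding is projectively normal \cite{Sek}.

Embedded abelian schemes are represented by a quasi-projective $\Z$-scheme, which is locally closed in the Hilbert scheme of pointed subschemes of $\P^h$ \cite[Proposition~7.3]{MFK}. It is smooth over $\Z$, because principally polarized abelian schemes have unobstructed deformations \cite[Chapter~I]{FC}.

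Let $\MM_G$ be the total space of the universal family. It is a fixed smooth scheme. Its points are pairs $u=(A,P)$, consisting of an embedded abelian scheme and a section. The group law is a fixed morphism, and so is the formation of products by the Segre embedding.
\end{art}

\begin{art}[Relative cohomology]\label{art:D}
Let $Y/S$ be an abelian scheme or a smooth projective family of geometrically connected curves, with two sections $P,R$. Let $D(Y;P,R)$ be the first hyperdirect image of the complex
\[
\operatorname{Cone}\bigl(\Omega^\bullet_{Y/S}\to P_*\OO_S\oplus R_*\OO_S\bigr)[-1].
\]
It is contravariant in $(Y;P,R)$, commutes with base change, and sits in an exact sequence
\begin{equation}\label{eq:ext}
0\to\OO_S\cdot\one\to D(Y;P,R)\to H^1_\dR(Y/S)\to0 .
\end{equation}
On an affine open containing both sections, a class is represented by a pair $(\omega,c)$ of a closed form and a scalar, modulo the pairs $(dh,h(R)-h(P))$. Here $\one=(0,1)$.

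For $u=(A,P)$ we write $D_u=D(A;0,P)$. These modules form a fixed bundle $D$ of rank $2G+1$ on $\MM_G$, and we use local bases beginning with $\one$. The module $\Omega_A$ of invariant differentials is a direct summand of $D_u$ through $\eta\mapsto(\eta,0)$.

The bundle $D$ carries the Gauss--Manin connection. Pullback maps are horizontal for it, and so is \eqref{eq:ext}, with the trivial connection on the left. Its $p$-curvature is nilpotent, since this holds for $H^1_\dR$ by \cite[Theorem~5.10]{Kat}. Hence Section~\ref{sec:transport} applies to $D$.
\end{art}

\begin{lemma}\label{lem:KS}
At every point $u=(A,P)$ of $\MM_G$, the map $\Omega_A\otimes T_u\MM_G\to D_u/\Omega_A$ induced by $\nabla$ is surjective.
\end{lemma}

\begin{proof}
By Nakayama's lemma we may work over a field. The target is an extension of $H^1(A,\OO_A)$ by the line spanned by $\one$. A tangent vector $\zeta$ that moves only $P$ sends $\eta$ to $\pm\eta(\zeta)\one$, so the image contains $\one$.

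The Kodaira--Spencer map identifies the first-order deformations of $(A,\lambda)$ with the symmetric homomorphisms $\Omega_A\to H^1(A,\OO_A)\cong\Omega_A^\vee$ \cite[III, \S9]{FC}. The images of these homomorphisms span $H^1(A,\OO_A)$.
\end{proof}

\begin{art}[The Coleman functional]\label{art:I}
Coleman's integrals of the second kind are defined on smooth projective varieties with good reduction, in any dimension \cite[\S2]{Co}. They are linear and satisfy $\int_P^Rdh=h(R)-h(P)$. They commute with pullback by morphisms of the models, and with extensions and automorphisms of the ground field. On a residue polydisc where the form is regular, they are given by termwise integration.

For $(Y;P,R)$ over $\OO$ we therefore have a linear functional
\[
I\colon D(Y;P,R)\to K,\qquad I(\omega,c)=c-\int_P^R\omega .
\]
It satisfies $I(\one)=1$ and is preserved by pullback maps. We write $I_u$ for this functional on $D_u$, and view it as a row vector. For $u\in\MM_G(W)$ we have $I_{\sigma u}=\sigma(I_u)$, because our bases are defined over $\Z$.
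\end{art}

\begin{proposition}\label{prop:horizontal}
If $u,u'\in\MM_G(\OO)$ are congruent modulo $p$, then $I_{u'}\,\tau_{u,u'}=I_u$.
\end{proposition}

\begin{proof}
The path from $u$ to $u'$ is a pair $(A,P)$ over $\OO\langle z\rangle$ that is constant modulo $p$. Since $\OO_1$ is finite, there is an integer $a\geq1$ with $aP\equiv0\pmod p$. The map $[a]^*\colon D(A;0,aP)\to D(A;0,P)$ is horizontal, preserves $I$, and is bijective after inverting $p$. So we may assume that $P\equiv0\pmod p$.

Both sections now lie in the generic fiber of the formal group of $A$, which is an open polydisc over the disc $|z|\leq1$. By the Poincar\'e lemma, the first de Rham cohomology of this polydisc relative to the two sections is $K\langle z\rangle\cdot\one$, with the trivial connection. Restriction to the polydisc thus gives a horizontal functional $D\otimes K\langle z\rangle\to K\langle z\rangle$.

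This functional is computed by termwise integration, so its fibers at $z=0$ and $z=1$ are $I_u$ and $I_{u'}$. It takes a constant value on each horizontal section, which proves the claim.
\end{proof}

\section{Computing isogenies}\label{sec:isog}

In this section $\Lambda$ is $\OO_N$ or the ring of dual numbers $\OO_N[\delta]$, and $A$ is an embedded abelian scheme of fixed dimension $G$ over $\Lambda$. A computation depending on an integer $\ell\geq2$ is \emph{cheap} if it takes $(\ell\log 2nN)^{O(1)}$ operations in $\Lambda$ and $k$, with exponent depending only on $G$. A cheap computation with $\ell=O(\log p)$ is fast.

Quotients are obtained by Mumford's descent of line bundles \cite[\S23]{Mu}, which also underlies the algorithm of Lubicz and Robert \cite{LR}. We give a version that works over $\Lambda$ in every residue characteristic.

\begin{art}[Finite algebras]\label{art:split}
A finite flat subscheme of $A$ is represented by its algebra $\Lambda'$, free of some rank $d$ over $\Lambda$, together with its tautological point in $A(\Lambda')$.

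Algorithms written for local rings are run over $\Lambda'$ by dynamic evaluation \cite{D5}. When an element $a$ is tested, linear algebra over $k$ gives the idempotent generating the ideal $(a^d)$ of $\Lambda'\otimes k$, and Newton iteration lifts it to $\Lambda'$. Then $a$ is a unit in one factor and nilpotent in the other, and we continue in both. At most $d$ factors arise, so the cost is multiplied by $(d\log 2nN)^{O(1)}$.
\end{art}

Put $\Gamma_a=H^0(A,\OO(a))$ for $a\geq1$. This is the degree $a$ part of the homogeneous coordinate ring, and it is free. Gaussian elimination with unit pivots gives a monomial basis in $a^{O(1)}$ operations.

\begin{lemma}\label{lem:interp}
Let $\varphi\colon A\to\P^b$ be a morphism with $\varphi^*\OO(1)\cong\OO(a)$. Let $Z\subset A$ be finite flat, with tautological point $z$. Assume that $\Gamma_{2a}\to H^0(Z,\OO(2a))$ is injective on the closed fiber. Then the solutions $(s_0,\dots,s_b)\in\Gamma_a^{b+1}$ of the linear system
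\[
s_i(z)\,\varphi(z)_j=s_j(z)\,\varphi(z)_i\qquad(0\leq i,j\leq b)
\]
are the scalar multiples of a tuple of forms defining $\varphi$. Elimination with unit pivots finds this tuple. The assumption on $Z$ holds in the following cases.
\begin{enumerate}
\item $Z$ is the infinitesimal neighborhood of the origin of order $2a\deg A$.
\item $a=1$ and $Z=A[\nu]$. Here $\nu$ is a suitable power of $2$ if $p\neq2$, and a suitable power of $3$ if $p=2$. Both powers depend only on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_0,\dots,\varphi_b\in\Gamma_a$ define $\varphi$. The restriction map is split injective, so the system says that $s_i\varphi_j=s_j\varphi_i$ in $\Gamma_{2a}$. The $\varphi_i$ have no common zero, so $s$ is a scalar multiple of $(\varphi_i)$. The same holds over the residue field. Hence the system has a unit minor of size one less than the number of unknowns, and unit pivots suffice.

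(1) A divisor in $|\OO(2a)|$ has degree $2a\deg A$, and its multiplicity at a point is at most its degree.

(2) Let $\ell_0\in\{2,3\}$. On the moduli scheme over $\Z[1/\ell_0]$, the locus where $\Gamma_2$ restricts injectively to $A[\ell_0^j]$ is open and grows with $j$. These loci cover the scheme, because the $\ell_0$-power torsion is dense in each fiber. By quasi-compactness, one of them is the whole scheme.
\end{proof}

In case (1), $Z$ has rank $O(a^G)$, and Newton iteration computes its tautological point.

\begin{lemma}\label{lem:torsion}
For an integer $\ell\geq2$ prime to $p$, computing $A[\ell]$ is cheap. So is lifting a point of $A[\ell]$ through a nilpotent ideal of a free $\Lambda$-algebra of rank $\ell^{O(1)}$.
\end{lemma}

\begin{proof}
We have $[\ell]^*\OO(1)\cong\OO(\ell^2)$, and we can evaluate $[\ell]$ with the group law. Lemma~\ref{lem:interp}(1) gives forms defining $[\ell]$, and hence equations for the \'etale scheme $A[\ell]$. Its points lift uniquely, by Newton iteration on these equations.

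The number of variables is bounded. So linear algebra with Macaulay matrices gives the algebra of $A[\ell]\otimes k$ in $\ell^{O(1)}$ operations in $k$, one affine chart at a time. Adjoining the coordinates one by one and splitting as in \ref{art:split}, we write this algebra as a product of towers of monic extensions. Lift the monic polynomials arbitrarily to $\Lambda$, and then lift the tautological point. The result is a finite \'etale scheme mapping isomorphically to $A[\ell]$.
\end{proof}

\begin{proposition}\label{prop:quotient}
Let $\ell\neq p$ be an odd prime, and let $H\subset A[\ell]$ be a maximal isotropic subgroup scheme. It is cheap to compute an embedding of $A/H$, with its induced principal polarization, and forms of degree $\ell$ defining $\varphi\colon A\to A/H$.
\end{proposition}

\begin{proof}
We have $\varphi^*L_{A/H}^3\cong L_A^{3\ell}\cong\OO(\ell)$. This gives an action $x\mapsto T_x$ of $H$ on $\Gamma_\ell$, whose invariants are the sections of $L_{A/H}^3$. Let $\iota$ be the automorphism of $\Gamma_\ell$ induced by $[-1]$, which is defined up to a scalar. Since $H$ is killed by $\ell$ and $L_{A/H}$ is symmetric,
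\[
T_x^\ell=1,\qquad \iota T_x\iota^{-1}=T_x^{-1}.
\]

Let $x$ be the tautological point of $H$, defined over the algebra $\Lambda'$. Apply Lemma~\ref{lem:interp}(1) over $\Lambda'$ to translation by $x$ followed by the embedding given by $\Gamma_\ell$. This yields $T=cT_x$ for an unknown unit $c$. The same lemma yields $\iota$. Now $T^\ell=c^\ell$ and $\iota T\iota^{-1}T=c^2$. As $\ell$ is odd, these two values determine $c$, and hence $T_x$.

The matrix $\ell^{-G}\operatorname{Tr}_{\Lambda'/\Lambda}(T_x)$ is the projector onto the invariants, and a basis of its image defines $\varphi$. The relations of bounded degree among these forms give the Hilbert point of $A/H$, and its origin is $\varphi(0)$. By \ref{art:moduli}, these data give the moduli point.
\end{proof}

We recover the action of an isogeny on $D$ from its action on invariant differentials, by deforming it to first order. The Kodaira--Spencer map is used for a related purpose in \cite{KPR}.

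\begin{proposition}\label{prop:pullback}
Let $M$ be a product of distinct odd primes $\ell\neq p$, all of size $O(\log p)$. Let $u=(A,P)\in\MM_G(\OO_N)$. Let $H=\bigoplus H_\ell\subset A[M]$ be maximal isotropic, and suppose that the $H_\ell$ are given. Then it is fast to compute $\varphi\colon A\to A/H$ as a chain of isogenies, the point $u'=(A/H,\varphi P)$, and the matrix of $\varphi^*\colon D_{u'}\to D_u$. The embedding of $A/H$ may be changed by any given projective transformation.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:quotient} to one prime at a time, and push the remaining subgroups forward. They stay maximal isotropic. This gives $\varphi$ and $u'$.

Let $\zeta$ run through a basis of $T_u\MM_G$, viewed as points over $\OO_N[\delta]$. Lift the $H_\ell$ to $A_\zeta$ by Lemma~\ref{lem:torsion}, and repeat the computation with the same pivots and the same final transformation. We obtain a tangent vector $\zeta'$ at $u'$ and a deformation $\varphi_\zeta$ of $\varphi$. Differentiating the forms at the origin gives the action of $\varphi_\zeta$ on invariant differentials.

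The connection gives isomorphisms $D_\zeta\cong D_u[\delta]$ and $D_{\zeta'}\cong D_{u'}[\delta]$, computed by fixed formulas. They identify $\varphi_\zeta^*$ with $\varphi^*\otimes1$. Indeed, the triples consisting of $u$, $H$ and an embedding of $A/H$ form a smooth scheme over $\Z[1/M]$, and pullback by the universal isogeny on that scheme is horizontal.

Let $\eta$ run through a basis of the invariant differentials at $\zeta'$, and write $\eta=\eta_0+\delta\eta_1$ in $D_{u'}[\delta]$. Then
\[
\varphi_\zeta^*\eta=\varphi^*\eta_0+\delta\,\varphi^*\eta_1\quad\text{in }D_u[\delta],
\]
and the left side is known. Since $\varphi_\zeta$ is \'etale, the $\varphi_\zeta^*\eta$ form a basis of the invariant differentials at $\zeta$. By Lemma~\ref{lem:KS}, the vectors $\varphi^*\eta_0$ and $\varphi^*\eta_1$ span $D_u$ as $\zeta$ and $\eta$ vary. Select a basis among them. The corresponding vectors $\eta_0,\eta_1$ then form a basis of $D_{u'}$, and we know $\varphi^*$ on that basis.
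\end{proof}

\section{Computing the action of Frobenius}\label{sec:frob}

For $u\in\MM_g(\OO)$, let $\Frob(u)\in\MM_g(\OO_1)$ be obtained by raising the coordinates of $u$ modulo $p$ to the $p$-th power. In this section $u=(A,P)$ and $u'=(A',P')$ are points of $\MM_g(\OO)$ with $u'\equiv\Frob(u)\pmod p$.

Over $\OO_1$ we have the relative Frobenius $F\colon A\to A'$. It raises projective coordinates to the $p$-th power and sends $P$ to $P'$. Its adjoint $V$ with respect to the polarizations satisfies $VF=p$ and $FV=p$.

Let $M$ be the shortest initial product of the primes $\ell\geq5$, $\ell\neq p$, that exceeds $p$. By Chebyshev's estimate, its prime factors are $O(\log p)$. Write $M-p$ as a sum of four squares, which takes expected time $(\log p)^{O(1)}$ \cite{PT}. Multiplication by the corresponding quaternion is a matrix $\alpha\in M_4(\Z)$ with $\alpha^t\alpha=\alpha\alpha^t=M-p$.

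Put $B=A^4\times A'^4$, with the product polarization. Following \cite{Kan,Ro}, define an endomorphism of $B$ over $\OO_1$ by
\[
\Theta(x,y)=(\alpha x-Vy,\;Fx+\alpha^ty).
\]

\begin{lemma}\label{lem:kani}
The pullback of the polarization by $\Theta$ is $M$ times the polarization, and
\[
\ker\Theta=\{(\alpha^tx,-Fx):x\in A[M]^4\}.
\]
This group is maximal isotropic in $B[M]$.
\end{lemma}

\begin{proof}
The adjoint of $\Theta$ is $\Theta^\dagger(x,y)=(\alpha^tx+Vy,-Fx+\alpha y)$. Since $F$ and $V$ commute with integer matrices, $\Theta^\dagger\Theta=M$. This proves the first assertion, and shows that $\ker\Theta$ is maximal isotropic of order $M^{8g}$.

We have $\Theta(\alpha^tx,-Fx)=(Mx,0)$, and $F$ is injective on $A[M]$. So the displayed group lies in the kernel and has the same order.
\end{proof}

Since $B[M]$ is \'etale, $\ker\Theta$ lifts uniquely to a maximal isotropic $H\subset B[M]$ over $\OO$. Let $\varphi\colon B\to B'=B/H$ be the quotient. Over $\OO_1$ there is a unique isomorphism $\theta\colon B'\to B$ with $\theta\varphi=\Theta$, and it respects the principal polarizations.

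Let $i\colon A\to B$ be the inclusion of the first copy of $A$, and let $\mathrm{pr}\colon B\to A'$ be the projection to the first copy of $A'$. Put
\[
Q=\bigl(\alpha(P,0,0,0),\;(P',0,0,0)\bigr)\in B(\OO).
\]
Then $\mathrm{pr}(Q)=P'$, and over $\OO_1$ we have
\begin{equation}\label{eq:block}
\Theta(iP)=Q,\qquad \mathrm{pr}\circ\Theta\circ i=F.
\end{equation}

\begin{algorithm}[One Frobenius step]\label{alg:frob}\

\textbf{Input}: The points $u,u'$ modulo $p^N$, and the matrix $\alpha$.

\textbf{Output}: The matrix modulo $p^N$ of a linear map $\Phi\colon D_{u'}\to D_u$.
\begin{enumerate}
\item For each prime $\ell\mid M$, compute $A[\ell]^4$ with its tautological point $x$. Form $(\alpha^tx,-Fx)$ modulo $p$, and lift it to a point of $B[\ell]$. This represents $H_\ell$.
\item Compute $\varphi\colon B\to B'$ by Proposition~\ref{prop:pullback}.
\item Take $\nu$ as in Lemma~\ref{lem:interp}(2) for $G=8g$. Let $(x,x')$ be the tautological point of $A[\nu]^4\times A[\nu]^4$ over $\OO_1$. Find the projective transformation inducing $\theta$ from the relation
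\[
\theta\bigl(\varphi(x,Fx')\bigr)=\bigl(\alpha x-px',\;F(x+\alpha^tx')\bigr).
\]
Lift it to $\OO_N$ and apply it to the embedding of $B'$.
\item Put $b=(B,Q)$ and $b'=(B',\varphi(iP))$. Compute $\varphi^*\colon D_{b'}\to D_{(B,iP)}$ by Proposition~\ref{prop:pullback}, and $\tau_{b,b'}$ by Proposition~\ref{prop:transport}.
\item Return $\Phi=i^*\circ\varphi^*\circ\tau_{b,b'}\circ\mathrm{pr}^*$.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:frob}
Algorithm~\ref{alg:frob} is fast. Its output is the reduction of a matrix over $\OO$ satisfying
\[
\Phi=\begin{pmatrix}1&y\\0&E\end{pmatrix},\qquad I_u\Phi=I_{u'},\qquad v(\Phi^{-1})\geq-1 .
\]
Here $E$ is the matrix of the crystalline map $F^*\colon H^1_\dR(A'/\OO)\to H^1_\dR(A/\OO)$.
\end{proposition}

\begin{proof}
We first justify Steps (3) and (4). The isomorphism $\theta$ respects the polarizations, so it is induced by a projective transformation. The integer $\nu$ is prime to $pM$, so $\varphi(x,Fx')$ is the tautological point of $B'[\nu]$. Thus Lemma~\ref{lem:interp}(2) determines the transformation. After Step (3), $\theta$ is the identity, and $b\equiv b'\pmod p$ by \eqref{eq:block}.

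Evaluating $F$, or multiplying by $p$ or by an entry of $\alpha$, takes $O(\log p)$ operations. The maps $i^*$ and $\mathrm{pr}^*$ are fixed bundle maps. All remaining steps are fast by Lemma~\ref{lem:torsion} and the two propositions cited in the algorithm.

The embedding of $B'$ computed modulo $p^N$ lifts to $\OO$. So the output is the reduction of a composite of four maps defined over $\OO$. Each of them preserves $\one$. The three pullbacks preserve the Coleman functional by \ref{art:I}, and $\tau_{b,b'}$ preserves it by Proposition~\ref{prop:horizontal}. This gives the shape of $\Phi$ and the identity $I_u\Phi=I_{u'}$.

The ideal $p\OO$ has divided powers, for every $p$ and every ramification index. Hence the de Rham cohomology of an abelian scheme over $\OO$ is the crystalline cohomology of its reduction modulo $p$, and is functorial in that reduction. For two congruent fibers of a family, the identity of the reductions induces parallel transport \cite[\S\S6--7]{BO1}. Therefore
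\[
E=(\mathrm{pr}\circ\theta\circ\varphi\circ i)^*=F^*
\]
by \eqref{eq:block}. Finally $pE^{-1}=V^*$ is integral, so $p\Phi^{-1}$ is integral.
\end{proof}

\section{Computing Coleman integrals}\label{sec:integrals}

\subsection{Preparation}

Let $J$ be the Jacobian of the model of $X$. The map $x\mapsto[x-P]$ induces an isomorphism on $H^1_\dR$. By \eqref{eq:ext}, it induces an isomorphism
\begin{equation}\label{eq:jac}
D(J;0,[R-P])\cong D(X;P,R),
\end{equation}
which preserves $I$.

Locally on $\mathcal X\times_T\mathcal X$ we can choose an embedding of the relative Jacobian. Then $u_0=(J,[R-P])\in\MM_g(\OO)$ is the value of a fixed morphism at the input, and \eqref{eq:jac} is a fixed bundle map. The pairs $(\omega_i,0)$ define fixed sections of its right side, and $\int_P^R\omega_i=-I(\omega_i,0)$. So it suffices to compute $I_{u_0}$ modulo $p^N$.

Put $s=\lceil\log_pe\rceil$. The $p^s$-th power map on $\OO_1$ kills the maximal ideal, so it factors through $k=W/p\subset\OO_1$. Hence $\Frob^s(u_0)$ is a point of $\MM_g(k)$. It is obtained by reducing $u_0$ to $k$ and raising the coordinates to the power $p^s$.

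\subsection{The algorithm}

\begin{algorithm}[Integrals on a basis]\label{alg:main}\

\textbf{Input}: The point $u_0\in\MM_g(\OO)$ and an integer $N\geq1$.

\textbf{Output}: The row vector $I_{u_0}$ modulo $p^N$.
\begin{enumerate}
\item Compute $\alpha$ as in Section~\ref{sec:frob}, and put $N'=N+2s$.
\item Work modulo $p^{N'}$. If $s>0$, lift $\Frob^j(u_0)$ to $u_j\in\MM_g(\OO)$ for $0<j<s$, and lift $\Frob^s(u_0)$ to $u_s\in\MM_g(W)$. If $s=0$, take $W=\OO$.
\item Apply Algorithm~\ref{alg:frob} over $W$ to $(u_s,\sigma u_s)$, with output $\Phi$. Put $\Phi^{(j)}=\Phi\,\sigma(\Phi)\cdots\sigma^{j-1}(\Phi)$. Compute
\[
\Phi^{(f)}=\begin{pmatrix}1&y_f\\0&E_f\end{pmatrix}
\]
by doubling, using $\Phi^{(i+j)}=\Phi^{(i)}\sigma^i(\Phi^{(j)})$.
\item If $\det(1-E_f)\equiv0\pmod{p^{N'}}$, or if $N'<N+2s+2v(\det(1-E_f))$, double $N'$ and return to Step (2).
\item For $0\leq j<s$, apply Algorithm~\ref{alg:frob} over $\OO$ to $(u_j,u_{j+1})$, with output $\Phi_j$. Put $\Psi=\Phi_0\cdots\Phi_{s-1}$.
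\item Return $\bigl(1,\;y_f(1-E_f)^{-1}\bigr)\Psi^{-1}$.
\end{enumerate}
\end{algorithm}

\subsection{Precision and complexity bounds}

\begin{proposition}\label{prop:precision}
Algorithm~\ref{alg:main} is correct, and it stops with $N'\leq2(N+2s+2\mu)$.
\end{proposition}

\begin{proof}
We first consider the exact matrices. Proposition~\ref{prop:frob} and \ref{art:I} give $I_{u_s}\Phi=\sigma(I_{u_s})$. Since $\sigma^f=1$, it follows that $I_{u_s}\Phi^{(f)}=I_{u_s}$. Writing $I_{u_s}=(1,x)$, we get
\[
x(1-E_f)=y_f .
\]
The matrix $E_f$ represents the $p^f$-power Frobenius on the crystalline cohomology of a Frobenius twist of $J_k$. This twist is isogenous to $J_k$. By \cite{KM}, the characteristic polynomial of $E_f$ is the Weil polynomial of $J_k$. In particular $\det(1-E_f)=\#J(k)$, which is nonzero of valuation $\mu$. This determines $x$ and proves the bound on $N'$.

Proposition~\ref{prop:frob} also gives $I_{u_0}\Psi=I_{u_s}$. So the formula in Step (6) is exact.

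We now bound the errors. By Cramer's rule, $v(I_{u_s})\geq-\mu$, and the matrices modulo $p^{N'}$ determine $I_{u_s}$ modulo $p^{N'-2\mu}$. Next, $v(\Psi^{-1})\geq-s$ and $N'>s$, so $\Psi$ modulo $p^{N'}$ determines $\Psi^{-1}$ modulo $p^{N'-2s}$. The error in the product therefore has valuation at least
\[
\min\{N'-2\mu-s,\;N'-2s-\mu,\;2N'-2\mu-2s\}\geq N'-2\mu-2s\geq N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness follows from \eqref{eq:jac} and Proposition~\ref{prop:precision}. We have $s=O(\log n)$, so the working precision is $O(N+\mu+\log n)$, and it is doubled $O(\log(\mu+2))$ times.

Each pass makes at most $s+1$ calls to Algorithm~\ref{alg:frob}, and $O(\log 2n)$ Newton lifts, matrix operations and applications of powers of $\sigma$. All of these are fast at the working precision, by Proposition~\ref{prop:frob} and Lemma~\ref{lem:basic}. The determinants inverted in Step (6) have valuation $O(\mu+s)$, so that step is fast as well. This gives the stated bound.
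\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
Take $K$ unramified with residue field $\F_{p^n}$. The Jacobian of the fiber, with its zero section, is a point of $\MM_g(\F_{p^n})$. Since $\MM_g$ is smooth, it lifts to a point $u\in\MM_g(W)$. The curve itself need not be lifted. Algorithm~\ref{alg:frob} applied to $(u,\sigma u)$ gives the Frobenius matrix $E$ modulo $p^N$, which proves the first assertion.

Step (3) of Algorithm~\ref{alg:main} then gives the Weil polynomial modulo $p^N$, within the same time bound. Its coefficients are integers of absolute value at most $4^gp^{gn}$. So $N=gn+2g+2$ determines them, and with them the zeta function.
\end{proof}

\end{document}
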